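\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}

\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\Ker}{Ker}
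\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[A cube root bound for almost commuting matrices]{A cube root bound for almost commuting matrices in the rank metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two $n\times n$ matrices over an algebraically closed field, whose commutator has rank at most $r$, can be made to commute by perturbations of rank $O\big((rn^2\log(2n/r))^{1/3}\big)$. Invertibility can be preserved, and no normality is assumed. Thus the commutation relation is stable in the rank metric with every H\"older exponent below $1/3$. The proof encodes the matrices in a complex of sheaves on the projective plane, and turns this complex into a finite length sheaf by Hecke modifications along curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Rosenthal \cite{R} and Halmos \cite{H} asked whether two matrices which almost commute must be close to two matrices which commute, with estimates independent of the size. The answer depends on the metric. In the operator norm, it is positive for self-adjoint matrices \cite{L} and negative for unitary ones \cite{V} (although see \cite{LS} for a flexible version). In the Hamming metric on permutations, it is positive by \cite{AP}. Finding the rate of approximation is a separate problem: for self-adjoint matrices, the distance is bounded by a constant times the square root of the norm of the commutator \cite{KS}, and for permutations a polynomial rate was obtained in \cite{BM}.

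\subsection{}
We will study the \textbf{rank metric} $d(X,X')=\frac1n\rk(X-X')$ on $n\times n$ matrices. The closest earlier result is due to Elek and Grabowski \cite{EG}: almost commuting tuples of unitary or self-adjoint matrices are near commuting tuples in this metric. No rate is stated there, and the proof is a tiling argument which relies on orthogonal complements. The case of arbitrary invertible matrices is raised in \cite[Remark 2]{EG}, and is recorded as open by Bauer, Blachar and Greenfeld \cite{BBG}. In general both matrices have to be moved, by \cite[Theorem 8]{GR}. We will solve the following quantitative form of the question for pairs.
\begin{align*}
\textbf{Problem:}&\text{ bound the rank distance from an arbitrary pair }(X,Y)\text{ to a}\\
&\text{ commuting pair by an explicit power of }\tfrac1n\rk[X,Y]
\end{align*}

\subsection{}
Fix an algebraically closed field $\BK$ of any characteristic. Throughout the paper, the constants implied by the notation $O(\cdot)$ are absolute.

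\begin{theorem}\label{thm:main}
Let $X,Y$ be $n\times n$ matrices over $\BK$ with $\rk[X,Y]\le r$, where $1\le r\le n$. There exist commuting $n\times n$ matrices $X',Y'$ such that
\begin{equation}\label{eqn:main}
\rk(X-X')+\rk(Y-Y')=O\left(\Big(rn^2\log\frac{2n}r\Big)^{1/3}\right)
\end{equation}
If $X$ and $Y$ are invertible, then $X'$ and $Y'$ may be chosen invertible.
\end{theorem}

Dividing by $n$, we obtain a statement in the terminology of \cite{BBG}.

\begin{corollary}
The algebra $\BK[x,y]$ and the group $\BZ^2$ are rank-stable. More precisely, a pair with $d(XY,YX)\le\varepsilon\le1$ lies within distance $O\big((\varepsilon\log\frac2\varepsilon)^{1/3}\big)$ of a commuting pair of the same size.
\end{corollary}

\subsection{}
Let us describe the argument. The ADHM construction \cite{ADHM} attaches to $(X,Y)$ a complex $G$ on $\BP^2$. Its cohomology sheaves are a torsion-free sheaf $\CE$ of rank $r$ and a finite length sheaf $T$ (see \cite[Chapter 2]{N} for stable data, and \cite[Section 5]{BFG} for the general case, which is due to Drinfeld). Taking the cone with an object of small cohomology changes $(X,Y)$ by matrices of small rank. Our task is to remove $\CE$ by such cones.

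Write $n=rt^3$. If the sections of $\CE(m)$ span most of the fiber along every curve, then the rank of $\CE$ can be divided by a constant at cost $O(rm)$. The remaining curves must be treated by \textbf{Hecke modifications}, also known as elementary transformations \cite{M}. The difficulty is that a modification of $\CE$ need not lift to $G$, because of an obstruction involving $T$, and we know nothing about $T$ except a bound on its length. In Section \ref{sec:multiple} we get around the obstruction by first enlarging and then shrinking $\CE$ along a thickening of the curve. Each repetition raises the order of the thickening by one, and $t$ repetitions cost $O(rt^2)$. A dimension count shows that $t$ repetitions suffice once $m$ is a large multiple of $t^2$. Both costs are then of order $rt^2=r^{1/3}n^{2/3}$.

We do not prove that the exponent $1/3$ is optimal, and we expect that it is not.

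\begin{conjecture}
The right-hand side of \eqref{eqn:main} may be replaced by a constant times $\sqrt{rn}$ times a fixed power of $\log\frac{2n}r$.
\end{conjecture}

\subsection{}
Section \ref{sec:complexes} translates the problem into geometry, states four propositions, and deduces Theorem \ref{thm:main} from them. Section \ref{sec:multiple} constructs the modifications along multiple curves. The four propositions are proved in Sections \ref{sec:estimates} and \ref{sec:general}.

\section{Matrices and complexes}\label{sec:complexes}

\subsection{}
Let $R=\BK[x,y,z]$ be the homogeneous coordinate ring of $\BP^2$. We set $\phi=xyz$ when proving the invertible case of Theorem \ref{thm:main}, and $\phi=z$ otherwise. In both cases, $L$ denotes the curve $\{\phi=0\}$. A line is called \textbf{standard} if it is either a component of $L$ or a general line. A sheaf supported in dimension $\le1$ is called \textbf{pure} if it has no non-zero subsheaf of finite length.

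For an object $B$ of the bounded derived category of coherent sheaves on $\BP^2$, let $h^*(B)=\sum_i\dim H^i(B)$ and
$$
\|B\|=h^*(B)+h^*(B(-1))+h^*(B(-2))
$$

\begin{definition}
Two objects $G,G'$ are \textbf{equivalent at cost} $N$ if they are joined by a zigzag of morphisms whose cones $B$ satisfy $\sum\|B\|\le N$.
\end{definition}

\noindent In this case $h^i(G(j))$ and $h^i(G'(j))$ differ by at most $N$ for $j\in\{0,-1,-2\}$, and so do the Euler characteristics.

\begin{definition}
We call $G$ \textbf{admissible} if its only cohomology sheaves are
$$
\CE=\CH^{-1}(G)\qquad\text{and}\qquad T=\CH^0(G)
$$
where $\CE$ is torsion-free, and $T$ has finite length and support disjoint from $L$. The \textbf{rank} of $G$ is the rank of $\CE$. Moreover:
\begin{enumerate}[leftmargin=*]
\item $G$ is $t$-\textbf{positive} if $\CE(t)|_\ell$ is globally generated for all standard lines $\ell$;
\item $\mu(G)$ is the maximum of $\dim\CE\otimes\BK(p)$ over all closed points $p$;
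\item for an integral curve $C$, we write $\cork_C(G,m)$ for the codimension of the span of $H^0(\CE(m))$ in the $\BK(C)$--vector space $\CE(m)\otimes\BK(C)$.
\end{enumerate}
\end{definition}

\noindent The cohomology sheaves of $G'$, $G_w$ will be denoted by $\CE',T'$ and $\CE_w,T_w$. In (1) it is enough to check generation at the generic point of $\ell$, since $\ell\cong\BP^1$.

\subsection{}\label{sub:pushout}
An admissible complex is determined up to isomorphism by $\CE$, $T$ and a class $v\in\Ext^2(T,\CE)$. Given a map of sheaves $\CE\to\CF$, the image of $v$ in $\Ext^2(T,\CF)$ defines the \textbf{push-out} $G_\CF$. There is a morphism $G\to G_\CF$, whose cone is the cone of $\CE\to\CF$ shifted by $1$.

\subsection{}\label{sub:adhm}
Let $V=\BK^n$, let $W=\BK^\rho$ for some $\rho\ge r$, and choose $I:W\to V$ and $J:V\to W$ with $[X,Y]+IJ=0$. The \textbf{ADHM complex} is
$$
G=\Big[V\otimes\CO(-1)\xrightarrow{\ a\ }(V\oplus V\oplus W)\otimes\CO\xrightarrow{\ b\ }V\otimes\CO(1)\Big]
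$$
placed in degrees $-2,-1,0$, where
$$
a=(x-zX,\ y-zY,\ zJ)^{\mathrm t}\qquad\qquad b=(zY-y,\ x-zX,\ zI)
$$
Both maps have rank $n$ outside the finitely many points $(x:y:1)$ such that $x$ is an eigenvalue of $X$ and $y$ is an eigenvalue of $Y$. These points are not on $L$. The cokernel of $a$ is locally free outside a finite set and has projective dimension $\le1$, so it is torsion-free. Hence $G$ is admissible of rank $\rho$.

If $\ell$ is the line through points $p\ne p'$, then $R\Gamma(G(-1)|_\ell)$ is computed by the map $b(p)a(p'):V\to V$ (see \cite[Section II.4.2]{OSS}). For the lines $z=0$, $x=0$, $y=0$ and the coordinate points, this map is $\pm1$, $\pm X$, $\pm Y$, respectively. Thus $\CE$ is trivial on the components of $L$, and hence on a general line. In particular, $G$ is $0$-positive. Taking cohomology term by term gives
\begin{equation}\label{eqn:adhm}
H^0(G(-1))=V,\qquad H^0(G)=V/IW,\qquad H^{-1}(G)=\Ker I
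\end{equation}
as well as $\chi(G(-1))=\chi(G(-2))=n$. The maps $H^0(G(-1))\to H^0(G)$ given by $x,y,z$ are induced by $X,Y,1$.

\begin{lemma}\label{lem:dictionary}
Suppose that the ADHM complex is equivalent at cost $N\ge\rho$ to a finite length sheaf $T$ supported away from $L$. Then there is a commuting pair $(X',Y')$ on $V$ with $\rk(X-X')+\rk(Y-Y')=O(N)$. If $\phi=xyz$, then $X'$ and $Y'$ are invertible.
\end{lemma}

\begin{proof}
By a Kronecker module we mean two vector spaces and three linear maps from the first to the second. Every complex $G$ defines one, namely $x,y,z:H^0(G(-1))\to H^0(G)$. Every pair of matrices defines one, namely $(X,Y,1)$.

The module of $T$ is that of the commuting pair $X'=x/z$, $Y'=y/z$ on $V'=H^0(T)$. These matrices are invertible if $\phi=xyz$. We have $|\dim V'-n|\le N$. Commuting matrices can be triangularized simultaneously, so by passing to an invariant subspace or adding an identity block, we may arrange that $\dim V'=n$.

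The modules $(X,Y,1)$ and $(X',Y',1)$ are now joined by a zigzag of morphisms whose kernels and cokernels have total dimension $O(N)$. Form the iterated fiber product of the zigzag, and take its image in the direct sum of the two ends. This gives subspaces
$$
U_1\subset U_0\subset V\oplus V'
$$
such that $X\oplus X'$ and $Y\oplus Y'$ map $U_1$ into $U_0$, and such that the projections of $U_0,U_1$ to $V,V'$ have kernels and cokernels of dimension $O(N)$. Choose a subspace of $U_1$ of dimension $n-O(N)$ on which both projections are injective. It lies in the graph of an isomorphism $\iota:V\to V'$. The map $(u,u')\mapsto u'-\iota u$ then has rank $O(N)$ on $U_0$. For $u$ in a subspace of $V$ of codimension $O(N)$, we have $(Xu,X'\iota u)\in U_0$. Hence $X'\iota-\iota X$ has rank $O(N)$, and the same holds for $Y$.
\end{proof}

\subsection{}
The next four propositions carry out the passage from the ADHM complex to a finite length sheaf. The first two are proved in Section \ref{sec:estimates}, and the last two in Section \ref{sec:general}.

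\begin{proposition}\label{prop:generators}
For any integer $q\ge1$, the ADHM complex is equivalent at cost $3n/q$ to a $0$-positive admissible complex $G'$ of rank $\rho$ with
$$
\mu(G')\le2\rho+2q\rho\log(1+n/\rho)
$$
\end{proposition}

\begin{proposition}\label{prop:spanning}
Let $t\ge1$ be an integer, and let $G$ be a $t$-positive admissible complex of rank $\rho\ge1$ with $h^0(G)\le\rho t^3$. Then $G$ is equivalent at cost $O(\rho t^2)$ to a $3t$-positive admissible complex $G'$ of rank $\rho$ with $\mu(G')\le\mu(G)+2\rho t$, such that for some integer $2\le m=O(t^2)$ we have
\begin{equation}\label{eqn:spanning}
\cork_C(G',m)<\frac\rho{64}\qquad\text{for all integral curves }C
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:rank}
Let $G'$ be as in Proposition \ref{prop:spanning}, and assume that $64$ divides $\rho$. Then $G'$ is equivalent at cost $O(\rho t^2)$ to a $3t$-positive admissible complex $G''$ of rank $\rho/64$ with $\mu(G'')\le\mu(G')+1$.
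\end{proposition}

\begin{proposition}\label{prop:one}
Let $G$ be admissible of rank one, and write $\CE=\CI_Z(e)$ for a finite subscheme $Z$. Assume that $h^0(G)\le2n$ and that $\cork_C(G,m)=0$ for all integral curves $C$. Let $1\le N\le n$ be an integer which is no smaller than any of
\begin{equation}\label{eqn:four}
m,\qquad|e|,\qquad\min(e,0)^2,\qquad h^0(\CE)
\end{equation}
Then $G$ is equivalent at cost $O(N+\mu(G)n/N)$ to a finite length sheaf supported away from $L$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda=\log_2(2n/r)$ and $N=(rn^2\Lambda)^{1/3}\ge r$. We may assume that $N/n$ is smaller than any given absolute constant, since otherwise $X'=Y'=1$ will do. Choose $s$ with $r\le64^s<64r$, and set
$$
\rho_i=64^{s-i},\qquad t_i=4^i\left\lceil(2n/\rho_0)^{1/3}\right\rceil\qquad(0\le i\le s)
$$
Then $\rho_it_i^3\ge2n$, while
$$
\sum_i\rho_it_i^2=O(r^{1/3}n^{2/3})=O(N),\qquad\qquad\sum_i\rho_it_i=O(r^{2/3}n^{1/3})=O(N^2/n)
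$$

Start from the ADHM complex of rank $\rho_0$, and apply Proposition \ref{prop:generators} with $q=\lceil n/N\rceil$. This costs $O(N)$ and gives $\mu=O(qr\Lambda)=O(N^2/n)$. For $i=0,\dots,s-1$, apply Propositions \ref{prop:spanning} and \ref{prop:rank} with $(\rho,t)=(\rho_i,t_i)$. Finally, apply Proposition \ref{prop:spanning} with $(\rho,t)=(1,t_s)$. The positivity hypothesis holds at each step because $t_{i+1}\ge3t_i$. The accumulated cost is always $O(N)$, hence at most $n$, so \eqref{eqn:adhm} gives the remaining hypothesis $h^0(G)\le2n\le\rho_it_i^3$.

We arrive at an admissible complex $G$ with $\CE=\CI_Z(e)$ and $\mu(G)=O(N^2/n)$, all of whose coranks vanish for some $m=O(t_s^2)=O(N)$. Since $G$ is $3t_s$-positive, we have $e\ge-3t_s$. Comparison with the ADHM complex shows that
$$
e=\chi(G(-2))-\chi(G(-1))\qquad\text{and}\qquad h^0(\CE)=h^{-1}(G)
$$
are $O(N)$. So all the numbers \eqref{eqn:four} are $O(N)$, and Proposition \ref{prop:one} applies with a constant multiple of $N$. Its cost is $O(N)$, and Lemma \ref{lem:dictionary} concludes the proof.
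\end{proof}

\section{Modifications along multiple curves}\label{sec:multiple}

\subsection{}
Fix an integral curve $C=\{f=0\}$ of degree $d$ which is not contained in $L$. Let $\eta$ be its generic point, and trivialize $\CO(1)$ at $\eta$. This Section is devoted to the following result.

\begin{proposition}\label{prop:hecke}
For any admissible complex $G$ of rank $\rho$, there exist admissible complexes $G=G_0,G_1,G_2,\dots$ with the following properties for all $w\ge1$.
\begin{enumerate}[leftmargin=*]
\item There are morphisms $G_{w-1}\to G'_w\leftarrow G_w$ whose cones $B$ satisfy
$$
h^*(B(j))=O\big(\rho wd(d+|j|)\big)\qquad\text{for all }j\in\BZ
$$
\item We have $\CE_w\subset\CE_{w-1}$, and the quotient is a torsion-free $\CO_C$--module of rank $\le\rho$.
\item There are classes $\alpha_1,\dots,\alpha_\rho\in H^0(G_w(1))$ killed by $f^w$, and a basis $e_1,\dots,e_\rho$ of $\CE_w\otimes\BK(C)$, with the following property. If $p_1,\dots,p_\rho$ are forms such that
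$$
\sum_ip_if^{w-1}\alpha_i=0\qquad\text{in }H^0(G_w(j))
$$
then $\sum_ip_ie_i$ is the value at $\eta$ of a global section of $\CE_w(j+d)$.
\end{enumerate}
\end{proposition}

\subsection{}
We first make the normal bundle of $C$ trivial. Let $g$ be a general form of degree $d$. It meets $C$ transversally in $d^2$ points, which are not on $L$ and near which $G$ is a shifted vector bundle. Let $\pi:S\to\BP^2$ be the blow-up of these points, and write $\CO(1)$ and $L$ also for their pull-backs. The fiber of
$$
\tau=f/g:S\to\BP^1
$$
over $0$ is identified with $C$. Its thickenings $C_w=\{\tau^w=0\}$ are Gorenstein curves with dualizing sheaf $\CO(d-3)$. The sheaf $\CO_{C_w}$ has a filtration with $w$ quotients isomorphic to $\CO_C$.

Admissibility makes sense on $S$. The complex $\pi^*G$ is admissible, and $R\pi_*$ preserves admissibility, cones and cohomology groups. We will construct the complexes $G_w$ on $S$, starting from $\pi^*G$, and push them forward at the end.

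We will repeatedly use the following facts about a coherent sheaf $\CF$ on $C_w$ with $H^1(\CF)=0$. They follow from the vanishing of $H^2$ on a curve.
\begin{enumerate}[leftmargin=*]
\item[(a)] If $\CF\to\CF'$ is surjective at $\eta$, then $H^1(\CF')=0$. In particular, $H^1(\CF(j))=0$ for $j\ge0$.
\item[(b)] If $p$ is a form of degree $\le j$ which is prime to $f$, then global sections of $\CF(j)$ can be prescribed arbitrarily modulo $p$. In particular, they generate $\CF_\eta$ if $j\ge1$.
\end{enumerate}

\subsection{}
To keep the support of $T$ away from $L$, we need some control at the points of $C\cap L$, where $C$ may be singular. Let $A$ be the semilocal ring of $C$ at these points. We regard forms as elements of $A$ by trivializing $\CO(1)$, so $\phi$ lies in the Jacobson radical. Let $\gamma$ be a non-zero partial derivative of $f$. It has degree $d-1$, and it lies in the conductor of $A$ in its normalization $\widetilde A$. Indeed, in an affine chart $dx=f_y\cdot dx/f_y$ is regular on the normalization, and $dx/f_y$ generates the dualizing sheaf (see \cite[Chapter IV]{S}).

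\begin{lemma}\label{lem:conductor}
Let $M$ be a finitely generated torsion-free $A$--module of rank $k$.
\begin{enumerate}[leftmargin=*]
\item There are $k$ elements of $M$ whose span contains $\gamma^2M$. This remains true if they are changed modulo $\gamma^2\phi M$.
\item There are $k$ elements of $M^*$ such that the image of the resulting map $M\to A^k$ contains $\gamma^2A^k$. This remains true if they are changed modulo $\gamma^2\phi M^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\widetilde AM$ is free over the principal ideal domain $\widetilde A$. Let $u_i$ be a basis and $u_i^*$ the dual basis. For (1), take the elements $\gamma u_i\in M$. Their span contains $\gamma^2\widetilde AM$, and by Nakayama's lemma it is not affected by the allowed changes. For (2), take the functionals $\gamma u_i^*\in M^*$. After an allowed change, their values on the elements $\gamma u_j$ still form $\gamma^2$ times an invertible matrix.
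\end{proof}

\subsection{}
Let $G$ be admissible on $S$. Its local cohomology along $C$ is a quasi-coherent sheaf $\CK=\CK(G)$ placed in degree $0$, which fits in an exact sequence
$$
0\to\CE(*C)/\CE\to\CK\to\CH^0_C(T)\to0
$$
Here $(*C)$ means that poles of any order along $C$ are allowed. There is an exact triangle $\CK\to G\to G(*C)$. We set
$$
\CK_w=\Ker(\tau^w:\CK\to\CK)
$$
This is a coherent sheaf on $C_w$. At $\eta$ and near $L$ it equals $\tau^{-w}\CE/\CE$, so it is generically free of rank $\rho$. The derived restriction of $G$ to $C_w$ has cohomology sheaves $\CK_w$ in degree $-1$ and $T|_{C_w}$ in degree $0$.

\begin{lemma}\label{lem:step}
Let $w\ge1$, and assume $H^1(\CK_{w-1}(G))=0$. Then there are admissible complexes and morphisms $G\to G'\leftarrow G''$, whose cones satisfy the estimate in Proposition \ref{prop:hecke}(1), such that
$$
H^1(\CK_w(G''))=0
$$
and $\CE''$ is the kernel of a map from $\CE$ to a torsion-free $\CO_C$--module of rank $\le\rho$.
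\end{lemma}

\begin{proof}
\emph{Step 1: enlarging $\CE$.} By (a), there is a largest subsheaf $\CP\subset\CK_w$ with $H^1(\CP(2d))=0$. It contains $\CK_{w-1}$. By maximality,
$$
\CN=\CK_w/\CP
$$
is a torsion-free $\CO_C$--module, say of rank $\rho-k$. Moreover $H^0(\CN(d))=0$, since a subsheaf $\CO_C(-d)\subset\CN$ would contradict maximality in view of $H^1(\CO_C(d))=0$.

By (b), there are sections $a_1,\dots,a_k$ of $\CP(5d)$ which form a basis of $\CP/\CK_{w-1}$ at $\eta$. If $w\ge2$, then division by $\tau$ defines a surjection $\CK_{w-1}\to\CN$ near $L$. By (b) and Lemma \ref{lem:conductor}(1), there are sections $a_{k+1},\dots,a_\rho$ of $\CK_{w-1}(5d)$ such that
\begin{equation}\label{eqn:choice}
\text{the span of }\tau^{-1}a_{k+1},\dots,\tau^{-1}a_\rho\text{ in }\CN\text{ contains }\gamma^2\CN\text{ near }L
\end{equation}
These sections define a map
$$
B:=\CO_{C_w}(-5d)^{\oplus k}\oplus\CO_{C_{w-1}}(-5d)^{\oplus(\rho-k)}\longrightarrow\CP
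$$
where the second summand is zero if $w=1$. It is an isomorphism at $\eta$. For $w=1$ this is clear. For $w\ge2$ it holds because the vectors $\tau^wa_i$ ($i\le k$) and $\tau^{w-1}a_i$ ($i>k$) form a basis of $\CE\otimes\BK(C)$. Since $B$ is pure, the map is injective.

Let $G'$ be the cone of $B\to\CK\to G$. We have an exact sequence
$$
0\to\CE\to\CE'\to B\to T\to T'\to0
$$
The stalk $\CE'_\eta$ is the preimage of $B_\eta$ in $\CE_\eta[\tau^{-1}]$. So the torsion of $\CE'$ vanishes at $\eta$. It also embeds in the pure sheaf $B$, and is therefore zero. Thus $G'$ is admissible, and $\CK':=\CK(G')=\CK/B$.

\medskip
\noindent\emph{Step 2: a vanishing statement.} The last equality gives an exact sequence
$$
0\to\CK_w/B\to\CK'_w\xrightarrow{\ \tau^w\ }B
$$
whose last map is onto near $L$. The largest finite length subsheaf of $\CK'_w$ is $\CP/B$. If $\CQ$ denotes the quotient by this subsheaf, then $\CQ$ is pure and we obtain
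\begin{equation}\label{eqn:q}
0\to\CN\to\CQ\to B
\end{equation}
Neither $\CN(d)$ nor $B(d)$ has sections, so $H^0(\CQ(d-3))=0$. By Serre duality on $C_w$, the sheaf $\CQ^*=\sHom(\CQ,\CO_{C_w})$ satisfies $H^1(\CQ^*)=0$.

\medskip
\noindent\emph{Step 3: the shape of $\CQ$ near $L$.} Let $\CQ_1\subset\CQ$ be the kernel of $\tau$. We claim that
\begin{equation}\label{eqn:even}
\gamma^2\CQ_1\subset\tau^{w-1}\CQ\qquad\text{near }L
\end{equation}
We may assume $w\ge2$. Since $\CQ$ is generically free over $\CO_{C_w}$, the subsheaves $\CQ_1$ and $\tau^{w-1}\CQ$ agree at $\eta$. Since $B/\tau^{w-1}B$ is pure, the image of $\CQ_1$ in $B$ lies in $\tau^{w-1}B$. Hence $\CQ_1=\tau^{w-1}\CQ+\CN$ near $L$. For $i>k$, a local section $\tau^{-w}a_i$ of $\CK$ defines a local section of $\CQ$, and multiplying it by $\tau^{w-1}$ gives $\tau^{-1}a_i\in\CN$. So \eqref{eqn:even} follows from \eqref{eqn:choice}.

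\medskip
\noindent\emph{Step 4: shrinking $\CE'$.} The sheaf $\CQ/\CQ_1\cong\tau\CQ$ is pure and $C_w$ is Gorenstein. Therefore the restriction map
$$
\CQ^*\to\sHom(\CQ_1,\CO_{C_w})=\sHom(\CQ_1,\tau^{w-1}\CO_{C_w})\cong\sHom(\CQ_1,\CO_C)
$$
is onto. By Step 2, (b) and Lemma \ref{lem:conductor}(2), there is a map
$$
\lambda:\CQ\to\CF:=\CO_{C_w}(5d)^{\oplus\rho}
$$
such that $\lambda(\CQ_1)\supset\gamma^2\tau^{w-1}\CF$ near $L$. By \eqref{eqn:even}, the image of $\CQ$ in $\CF|_C$ contains $\gamma^4\CF|_C$ near $L$. In particular, $\lambda$ is an isomorphism at $\eta$, hence injective.

Let $B'\subset\CF$ be the subsheaf of finite colength which equals $\lambda(\CQ)$ at the points of $C\cap L$ and equals $\CF$ elsewhere. The $w$ quotients of the filtration $B'\cap\tau^i\CF$ all lie between
$$
\gamma^4\cdot\CO_C(d+4)^{\oplus\rho}\qquad\text{and}\qquad\CO_C(5d)^{\oplus\rho}
$$
Hence $H^1(B')=0$. Since $h^*(\CO_C(j))=O(d(d+|j|))$, both $B$ and $B'$ satisfy the required estimate.

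The obstruction to extending $\CK'_w\to\CQ\to B'$ to a morphism $G'|_{C_w}[-1]\to B'$ lies in $\Ext^2_{C_w}(T'|_{C_w},B')$. This group is zero, because $B'$ is locally free on the Gorenstein curve $C_w$ near the support of $T'$. We obtain a morphism $G'\to B'[1]$, and we define $G''$ by the exact triangle
$$
B'\to G''\to G'\to B'[1]
$$
The induced map $\CE'\to B'$ is the composition $\CE'\xrightarrow{\tau^{-w}}\CQ\xrightarrow{\lambda}B'$. It is onto at $\eta$ and near $L$, so $G''$ is admissible. We have $\CE''_\eta=\tau^w\CE'_\eta$, so the map $B'\to\CK_w(G'')$ given by the triangle is an isomorphism at $\eta$. By (a), $H^1(\CK_w(G''))=0$.

Finally, the composition $\CE'\to\CQ\to B$ agrees up to sign with the map $\CE'\to B$ of Step 1, as one may check at $\eta$. Its kernel is therefore $\CE$. By \eqref{eqn:q}, the sheaf $\CE''=\Ker(\CE'\to\CQ)$ is the kernel of a map $\CE\to\CN$.
\end{proof}

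\begin{proof}[Proof of Proposition \ref{prop:hecke}]
Since $\CK_0=0$, we may apply Lemma \ref{lem:step} for $w=1,2,\dots$ in turn. This gives complexes $G_w$ on $S$ with $H^1(\CK_w(G_w))=0$. Their direct images on $\BP^2$ satisfy (1) and (2).

For (3), use (b) to choose sections $\beta_1,\dots,\beta_\rho$ of $\CK_w(G_w)(1)$ which form a basis at $\eta$. Let $\alpha_i$ be their images in $H^0(G_w(1))$. Let $e_i$ be the leading coefficient of $\beta_i$, namely the class in $\CE_w\otimes\BK(C)$ of $f^w$ times a lift of $\beta_i$ to $\CE_{w,\eta}[\tau^{-1}]$. Suppose that $\beta=\sum_ip_if^{w-1}\beta_i$ maps to zero in $H^0(G_w(j))$. The triangle $\CK\to G_w\to G_w(*C)$ shows that $\beta$ is the polar part of a global section $\sigma$ of $\CE_w(j)(*C)$. Since $f\beta=0$, the section $f\sigma$ has no pole. Its value at $\eta$ is $\sum_ip_ie_i$.
\end{proof}

\section{Counting arguments}\label{sec:estimates}

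\subsection{}
We now prove Proposition \ref{prop:spanning}. For an admissible complex $G$, consider the graded $R$--module with components $V_j=H^0(G(j))$. If $\ell$ is a standard line, then $G|_\ell=\CE|_\ell[1]$, and we have an exact sequence
\begin{equation}\label{eqn:line}
H^0(\CE(j))\to H^0(\CE(j)|_\ell)\to V_{j-1}\xrightarrow{\ \ell\ }V_j\to H^1(\CE(j)|_\ell)
\end{equation}
If $G$ is $t$-positive of rank $\rho$, then the last term vanishes for $j\ge t$ and has dimension $\le\rho t$ for $j\ge0$. Under the hypotheses of Proposition \ref{prop:spanning}, it follows that $\dim V_t\le2\rho t^3$.

Let $m=\kappa t^2$, where $\kappa$ is a large even integer to be fixed below. Until then, the implied constants do not depend on $\kappa$. We call an integral curve $C$ \textbf{bad} for a complex $G$ if $\cork_C(G,m)\ge\rho/64$.

\begin{lemma}\label{lem:bad}
Let $G$ be as in Proposition \ref{prop:spanning}, and let $\kappa>130$. The bad curves have total degree less than $t$, and none of them is contained in $L$.
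\end{lemma}

\begin{proof}
Suppose that some bad curves have total degree $\ge t$. A general line $\ell$ meets them in at least $t$ distinct points. At each of these, the sections of $\CE(j)$ span a subspace of codimension $\ge\rho/64$ of the fiber, for all $j\le m$. If $j\ge2t$, the sections of $\CE(j)|_\ell$ can be prescribed arbitrarily at $t$ points. So \eqref{eqn:line} gives
\begin{equation}\label{eqn:drop}
\dim V_{j-1}-\dim V_j\ge\rho t/64\qquad\text{for }2t\le j\le m
\end{equation}
Summing over $j$ yields $(\kappa-2)\rho t^3/64\le2\rho t^3$, a contradiction.

If a component $\ell$ of $L$ is bad, then $\CE|_\ell$ has a locally free quotient of rank $\ge\rho/64$ in which all sections of $\CE(j)$ vanish for $j\le m$. By $t$-positivity, the image of $H^0(\CE(j)|_\ell)$ in the sections of this quotient has dimension at least $(j-t+1)\rho/64$. We get \eqref{eqn:drop} again.
\end{proof}

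\begin{proof}[Proof of Proposition \ref{prop:spanning}]
List the curves which are bad for the given complex, and treat them one after the other. We keep track of a current complex, and of a form $F$ which is initially $1$. To treat the curve $C=\{f=0\}$, apply Proposition \ref{prop:hecke} to the current complex, and do the following for $w=1,2,\dots$:
\begin{itemize}[leftmargin=*]
\item replace the current complex $G_{w-1}$ by $G_w$; we call this a \textbf{step} of degree $\deg C$;
\item if $C$ is bad for $G_w$, multiply $F$ by $f$ and continue; otherwise, go on to the next curve.
\end{itemize}
We will show that $\deg F$ never exceeds $t$.

As long as $\deg F\le t$, the steps performed so far have total degree at most $\deg F+t\le2t$, by Lemma \ref{lem:bad}. By Proposition \ref{prop:hecke}(2), the current sheaf $\CE$ then contains the original one multiplied by a form of degree $\le2t$ which is prime to $\phi$. So the current complex is $3t$-positive. Consider the quantity
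$$
\Psi=\rk\big(F:V_{3t}\to V_{3t+\deg F}\big)
$$
Initially $\Psi\le2\rho t^3$. Every step has $wd\le2t$, so by Proposition \ref{prop:hecke}(1) it changes $\Psi$ and $\dim V_{3t}$ by $O(\rho t^2)$. There are at most $2t$ steps. Hence the steps change $\Psi$ by $O(\rho t^3)$ in total, and $\dim V_{3t}=O(\rho t^3)$ at all times.

\begin{claim}\label{claim:drop}
Assume that $\kappa$ is large and $\deg F\le t$. When $F$ is multiplied by the equation $f$ of a curve of degree $d$, the number $\Psi$ decreases by at least $\rho dm/300$.
\end{claim}

Grant the Claim for now. At the first moment when $\deg F>t$, the multiplications would have decreased $\Psi$ by at least $\kappa\rho t^3/300$. This is impossible if $\kappa$ is a large enough absolute constant, which we now fix. So the procedure terminates with a complex $G'$, after steps of total degree $\le2t$.

A step of degree $d$ costs $O(\rho wd^2)=O(\rho td)$, so the total cost is $O(\rho t^2)$. For every integral curve $C$, there is a moment at which $C$ is not bad and after which no step along $C$ occurs. The later steps do not change $\CE$ at the generic point of $C$. Global sections survive these steps after multiplication by a form of degree $\le2t$ which is non-zero on $C$. This proves \eqref{eqn:spanning}, with $m+2t$ in the role of $m$.

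Finally, $\CE/\CE'$ is pure, and its support has degree $\le2\rho t$ when counted with multiplicities. At a closed point $p$, it has a minimal presentation by a square matrix. The determinant defines the support, so the size of the matrix is at most $2\rho t$. Thus $\dim\Tor_1(\CE/\CE',\BK(p))\le2\rho t$, which gives $\mu(G')\le\mu(G)+2\rho t$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:drop}]
The current complex is $G_w$, and $F=F_1f^{w-1}$ with $F_1$ prime to $f$. Let $e=\deg F$. For $j\ge j_0=3t+e$, set
$$
U_j=F\cdot V_{j-e}\subset V_j,\qquad\qquad c_j=\dim U_{j+d}/fU_j
$$
By \eqref{eqn:line}, a general linear form maps $U_j$ onto $U_{j+1}$. So $\dim U_j$ and $c_j$ are non-increasing in $j$. The decrease of $\Psi$ equals $\dim U_{j_0}-\dim fU_{j_0}$, which is at least $c_{j_0}$. For every $j\ge j_0$, it is therefore at least
\begin{equation}\label{eqn:c}
c_j=\dim\Ker(f|_{U_j})-(\dim U_j-\dim U_{j+d})
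\end{equation}
Since $\dim U_{j_0}=O(\rho t^3)$, there is an index $m/2\le j\le m-d$ for which the difference in parentheses is $O(\rho t^3d/m)=O(\rho td)$. Fix such a $j$.

Let $\alpha_i,e_i$ be as in Proposition \ref{prop:hecke}(3). Since $C$ is bad, we may renumber them so that $e_1,\dots,e_k$ are linearly independent modulo the span of $H^0(\CE_w(m))$, for some $k\ge\rho/64$. Consider the map
$$
(R/f)_{j-e-1}^{\oplus k}\longrightarrow\Ker(f|_{U_j}),\qquad(p_i)\mapsto\sum_ip_iF\alpha_i
$$
It is injective. Indeed, if the sum vanishes, then $\sum_ip_iF_1e_i$ is the value of a section of $\CE_w(j+d)$. As $j+d\le m$, this forces $f$ to divide all the $p_i$. Moreover,
$$
\dim(R/f)_{j-e-1}\ge d(j-e-1-d)\ge dm/4
$$
So \eqref{eqn:c} is at least $\rho dm/256-O(\rho td)$, which exceeds $\rho dm/300$ for large $\kappa$.
\end{proof}

\subsection{}
Proposition \ref{prop:generators} follows from an estimate on finite length modules. This is the only place where the logarithm in \eqref{eqn:main} appears.

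\begin{lemma}\label{lem:socle}
Let $P$ be a quotient of $\BK[x,y]^{\oplus\rho}$ of dimension $\le n$, and let $q\ge1$ be an integer. The dual module $P^*$ has a submodule of codimension $\le n/q$ with at most $\rho+2q\rho\log(1+n/\rho)$ generators.
\end{lemma}

\begin{proof}
In a flat family of finite-dimensional modules, the dimension of the submodule generated by given sections is lower semicontinuous. By Gr\"obner degeneration (see \cite[Section 15.8]{E}), we may therefore assume that $P$ is a direct sum of $\rho$ quotients by monomial ideals. By concavity of the logarithm, it suffices to treat one summand of dimension $a$, with codimension $\le a/q$ and at most $1+2q\log(1+a)$ generators.

The summand corresponds to a Young diagram with rows $\lambda_1\ge\lambda_2\ge\cdots$. The functional dual to the last box of row $b$ generates the functionals dual to all the boxes of the $b\times\lambda_b$ rectangle. Write $b^+=b+\lfloor b/q\rfloor$, and define $b_1=1$ and $b_{i+1}=b_i^++1$. Since $b_{i+1}>(1+1/q)b_i$, at most $1+2q\log(1+a)$ of the $b_i$ are $\le a$. For these, take the rectangles given by the rows $b_i^+$. They cover at least $\lambda_{b^+}$ boxes of every row $b$. The map $b\mapsto b^+$ is injective, and it misses exactly the integers $j(q+1)-1$ for $j\ge1$. So the number of uncovered boxes is at most $\sum_{j\ge1}\lambda_{jq}\le a/q$.
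\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generators}]
Let $P=\CE^{\vee\vee}/\CE$. It is supported away from $L$, and it is a quotient of $\BK[x,y]^{\oplus\rho}$ by the Chinese remainder theorem. Since $\CE^{\vee\vee}$ is trivial on a general line, we have $H^0(\CE^{\vee\vee}(-1))=0$, and so
$$
\dim P\le h^1(\CE(-1))\le h^0(G(-1))=n
$$
Let $P_0\subset P$ be the annihilator of the submodule given by Lemma \ref{lem:socle}, and let $\CE'\subset\CE^{\vee\vee}$ be the preimage of $P_0$. The push-out $G'=G_{\CE'}$ is $0$-positive, and is equivalent to $G$ at cost $3\dim P_0\le3n/q$. At any closed point $p$,
$$
\dim\CE'\otimes\BK(p)=\rho+\dim\Tor_1(\CE',\BK(p))=\rho+\dim\Tor_2(P/P_0,\BK(p))
$$
The last term is the dimension of the socle of $P/P_0$ at $p$. It is at most the number of generators of $(P/P_0)^*$.
\end{proof}

\section{Modifications along general curves}\label{sec:general}

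\subsection{}
Let $G$ be admissible, and let $\Gamma$ be a smooth curve of degree $m$ along which $\CE$ is locally free. Any subsheaf $B\subset\CE(m)|_\Gamma$ has a preimage $\CE_B\subset\CE(m)$. The equation of $\Gamma$ gives an exact sequence
$$
0\to\CE\to\CE_B\to B\to0
$$
By Subsection \ref{sub:pushout}, $G$ is equivalent to $G_{\CE_B}$ at cost $\|B\|$. By Riemann--Roch,
\begin{equation}\label{eqn:size}
\|B\|=O\big(h^*(B)+m\rk B\big)
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Write $G$ instead of $G'$, and let $k=\rho/64$. By \eqref{eqn:spanning}, outside a finite set $\CE(m)$ is locally free and its sections span a subspace of dimension $\ge\rho-k+1$ in each fiber. At each such point, linear dependence of $\rho-k$ sections is a condition of codimension $\ge2$. So a general map
$$
\CO^{\oplus(\rho-k)}\to\CE(m)
$$
is injective on fibers outside a finite set. Its cokernel is torsion-free, because the torsion would have finite length, and an extension of a finite length sheaf by a locally free sheaf on a smooth surface splits.

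Let $\Gamma$ be a general curve of degree $m$. By semicontinuity, applied to the degeneration of $\Gamma$ to $m$ times a general line $\ell$, we have
$$
h^1(\CE(m)|_\Gamma)\le\sum_{j=1}^mh^1(\CE(j)|_\ell)\le9\rho t^2
$$
Start with $B=\CE(m)|_\Gamma$, which contains $\CO_\Gamma^{\oplus(\rho-k)}$ as a subbundle. Suppose $B$ has a section outside this subbundle. Choose a general point of $\Gamma$, and a functional on the fiber there which kills the subbundle but not the section. Replace $B$ by the kernel. This lowers $h^0(B)$ by one and does not change $h^1(B)$. Repeating at distinct points, we reach $h^0(B)=\rho-k$. Then $\|B\|=O(\rho t^2)$ by \eqref{eqn:size}.

The chosen sections lie in $\CE_B$. The quotient $\CE''=\CE_B/\CO^{\oplus(\rho-k)}$ is a subsheaf of $\CE(m)/\CO^{\oplus(\rho-k)}$, so it is torsion-free of rank $k$. The push-out $G''=G_{\CE''}$ is equivalent to $G$ at cost $\|B\|+\rho-k$. It is $3t$-positive, since $\CE\to\CE''$ is onto away from $\Gamma$. At the chosen points $\CE_B$ has $\rho+1$ generators, and elsewhere it equals $\CE(m)$. Hence $\mu(G'')\le\mu(G)+1$.
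\end{proof}

\subsection{}
It remains to treat rank one. The next Lemma allows us to change the extension class of a complex while keeping its cohomology sheaves fixed.

\begin{lemma}\label{lem:class}
Let $\CE=\CI_Z(e)$ with $e\ge0$, let $j\ge1$, and let $\sigma:\CO(-j)\to\CE$ be a non-zero map which defines a reduced curve in $\BP^2$. Let $T$ have finite length. If $v,v'\in\Ext^2(T,\CE)$ differ by an element of $\sigma_*\Ext^2(T,\CO(-j))$, then the corresponding complexes are equivalent at cost $O(j)$.
\end{lemma}

\begin{proof}
On a general curve $\Gamma$ of degree $j$, the section $\sigma$ cuts out a reduced divisor $D$. We have $\CE(j)|_\Gamma=\CO_\Gamma(D)$, and this line bundle has no $H^1$ since $e\ge0$. Let $D'\subset D$ be minimal such that $B=\CO_\Gamma(D')$ has no $H^1$. By minimality, every point of $D'$ is a base point of $B$. Hence $h^0(B)=1$, and $\|B\|=O(j)$ by \eqref{eqn:size}.

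The section $\sigma$ of $\CE(j)$ lies in $\CE_B$. Each of the two complexes is equivalent, at cost $\|B\|+1$, to its push-out along $\CE\to\CE_B\to\CE_B/\CO\sigma$. This map kills the image of $\sigma:\CO(-j)\to\CE$, so the two push-outs are isomorphic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
The linear system $H^0(\CI_Z(e+m))$ is non-zero and has no fixed component. So $Z$ is contained in a complete intersection of two forms of degree $e+m\le2N$. It therefore imposes independent conditions on forms of degree $\ge4N$. Setting $M=5N$, we get
\begin{equation}\label{eqn:vanishing}
H^1(\CE(M+i))=0\qquad\text{for all }i\ge0
\end{equation}

Let $\Gamma$ be a general curve of degree $M$, and let $\Pi$ be a set of $h^0(\CE(M)|_\Gamma)$ general points of $\Gamma$. The line bundle $B=\CE(M)|_\Gamma(-\Pi)$ has
$$
h^0(B)=0,\qquad h^1(B)=h^1(\CO_\Gamma(e+M))=h^0(\CO_\Gamma(-e-3))\le N
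$$
So at cost $O(N)$ we may replace $G$ by $G_\CF$, where
$$
\CF=\CE_B=\CI_{Z\cup\Pi}(e+M)
$$

Let $j=\lceil n/N\rceil$. We claim that $H^1(\CF(j))=0$. The Hilbert function of $Z$ is non-decreasing, so $h^1(\CE(j))\le h^1(\CE)\le h^0(G)\le2n$. Hence the image of $H^0(\CE(M+j))$ in $H^0(\CE(M+j)|_\Gamma)$ has dimension at least
$$
\chi(\CE(M+j)|_\Gamma)-h^1(\CE(j))\ge|\Pi|-N+jM-2n\ge|\Pi|
$$
Since the points of $\Pi$ are general on $\Gamma$, they impose independent conditions on this image. Together with \eqref{eqn:vanishing}, this proves the claim.

We also have $H^2(\CF(j-1))=0$. By Castelnuovo--Mumford regularity \cite[Lecture 14]{Mu}, the sheaf $\CF(j+1)$ is globally generated. So the sections of $\CF(j+2)$ embed the complement of $Z\cup\Pi$ in a projective space, and by Bertini's theorem a general one defines a reduced curve. Choose $\mu(G)+1$ general sections $\sigma_i$ of $\CF(j+2)$. They generate this sheaf at the finitely many points of the support of $T$. The functor $\Ext^2(T,-)$ is right exact and depends only on the stalks at these points. So the class of $G_\CF$ is a sum of elements of the groups $\sigma_{i*}\Ext^2(T,\CO(-j-2))$. Applying Lemma \ref{lem:class} once for each $i$, we find that $G_\CF$ is equivalent at cost $O(\mu(G)n/N)$ to
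$$
\CF[1]\oplus T
$$

Finally, let $\Pi'\subset\Pi$ be maximal such that $\CA=\CI_{Z\cup\Pi'}(e+M)$ has no $H^1$. Such a subset exists by \eqref{eqn:vanishing}. By maximality, all sections of $\CA$ vanish on $\Pi$, so
$$
h^0(\CA)=h^0(\CF)=h^0(\CE)\le N
$$
For $i\in\{0,1,2\}$ we have $h^0(\CA(-i))\le N$ and $h^2(\CA(-i))=0$, while $\chi(\CA(-i))$ differs from $\chi(\CA)=h^0(\CA)$ by $O(N)$. Thus $\|\CA\|=O(N)$. The exact triangle
$$
\CO_{\Pi\setminus\Pi'}\to\CF[1]\to\CA[1]
$$
shows that $\CF[1]\oplus T$ is equivalent at cost $O(N)$ to $\CO_{\Pi\setminus\Pi'}\oplus T$. This is a finite length sheaf supported away from $L$.
\end{proof}

\end{document}
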